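\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notations}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Sb{\mathbb{S}}
\newcommand\Lb{\mathbb{L}}
\newcommand\cF{\mathcal{F}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cS{\mathcal{S}}
\newcommand\eps{\varepsilon}
\newcommand\Sol{\mathrm{Sol}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\begin{center}\LARGE
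Reality and completeness of the excited states\\ of ADE T-systems
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine all entire solutions of the functional equations
$$\textstyle T_a(\theta+\frac{i\pi}h)\,T_a(\theta-\frac{i\pi}h)=1+\prod_b T_b(\theta)^{G_{ab}}$$
with massive asymptotics in a volume $r>0$, where $G$ is the adjacency matrix of an ADE Dynkin diagram with Coxeter number $h\ge3$. Nothing is assumed about zeros or reality. We prove that every solution is real, that the solutions form disjoint analytic branches over $0<r<\infty$, and that these branches are in bijection with the sets of Bethe--Yang quantum numbers. The remaining Dynkin diagrams and the tadpoles follow by folding. For the Yang--Lee Y-system we compute the limit $r\to0$ of every level and obtain exactly the spectrum of the minimal model $\mathcal M(2,5)$.
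\end{abstract}

{\small\tableofcontents}

\section{Introduction and summary}

This paper is about the functional equations which encode the finite-volume spectrum of the ADE scattering theories and of the scaling Yang--Lee model. Hilfiker and Runkel \cite{HR} proved that these equations have exactly one positive solution without zeros near the real axis, the ground state. They asked whether general statements can be made about the solutions with zeros, the excited states, and they recorded two expectations \cite[Sec.\,5]{HR}. In large volume the solutions should be parametrised by Bethe--Yang quantum numbers. In small volume those of the Yang--Lee model should match Virasoro states.

We prove both, as part of a classification of all solutions in every volume. We state the results first, and then describe earlier work and the method.

\subsubsection*{Main results}

\begin{notation}~
\begin{itemize}[leftmargin=1em]
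\item $G$ is the adjacency matrix of a Dynkin diagram of type $A$, $D$ or $E$ with $N\ge2$ nodes and Coxeter number $h$. We write $b\sim a$ if $G_{ab}=1$, and put $\gamma=\pi/h$.
\item $\mu$ is a positive eigenvector, $G\mu=2\cos\gamma\,\mu$, and $m=G\mu$ is the vector of masses.
\item $\eps_1,\dots,\eps_N\in\{\pm1\}$ are fixed signs. The standard case is $\eps_a=1$.
\item We use the matrix-valued functions
$$\Phi(u)=\frac1{2\pi}\int_{\R}e^{iku}\,(2\cosh k-G)^{-1}dk\ ,\qquad \chi(\theta)=2\pi\int_{-\infty}^{\theta/\gamma}\Phi(u)\,du\ .$$
Up to constants, the entries of $-G\chi$ are the scattering phases.
\end{itemize}
\end{notation}

The T-system is
\begin{equation}\label{T}
T_a(\theta+i\gamma)\,T_a(\theta-i\gamma)=1+Y_a(\theta)\ ,\qquad Y_a=\eps_a\prod_{b\sim a}T_b\ .\tag{T}
\end{equation}
It implies Zamolodchikov's Y-system $Y_a(\theta+i\gamma)Y_a(\theta-i\gamma)=\prod_{b\sim a}(1+Y_b(\theta))$.

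\begin{definition}\label{def:sol}
$\Sol(r)$ is the set of entire solutions $T=(T_a)$ of \eqref{T} for which the functions
$$t_a(\theta)=T_a(\theta)\,e^{-\mu_ar\cosh\theta}$$
are bounded, and bounded away from zero, for $|\Im\theta|\le\gamma$ and $|\Re\theta|$ sufficiently large.
\end{definition}

By Lemma~\ref{lem:asy} below, each such solution has an expansion
\begin{equation}\label{eq:E}
\log t_a(\theta)=\log c_{a,\pm}-\frac{h\,m_a}{|m|^2\sin\gamma}\,E_\pm\,e^{\mp\theta}+O(e^{-5|\theta|/4})\ ,\qquad \theta\to\pm\infty\ .
\end{equation}
Its \textsl{energy} is $E=\frac12(E_++E_-)$, and its momentum is $\frac12(E_+-E_-)$. A priori these are complex numbers.

\begin{theorem}\label{thm:real}
Let $r>0$. Every $T\in\Sol(r)$ is real on the line $\Im\theta=-\frac\pi2-\gamma$ and has real $E_\pm$. Only finitely many solutions have energy below a given bound.
\end{theorem}

\begin{definition}
A \textsl{sector} is a vector $c\in(\C^\times)^N$ with $c_a^2=\eps_a\prod_{b\sim a}c_b$. There are $\det(2-G)$ sectors, and they satisfy $|c_a|=1$. Put $\Lb_a=\{J\in\R\,|\,e^{2\pi iJ}=-c_a^2\}$, a translate of $\Z$. A \textsl{label} $(c,\cJ)$ consists of a sector $c$ and finite subsets $\cJ_a\subset\Lb_a$, $a=1,\dots,N$.
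\end{definition}

A label describes a state with $|\cJ_a|$ particles of mass $m_a$. Its \textsl{Bethe--Yang equations} are
\begin{equation}\label{BY}
m_ar\sinh\theta_{a,J}-\sum_b\sum_{K\in\cJ_b}(G\chi)_{ab}(\theta_{a,J}-\theta_{b,K})=2\pi J\ ,\qquad J\in\cJ_a\ .\tag{BY}
\end{equation}
For large $r$ they have a unique real solution, by the contraction principle. Our main result is the following.

\begin{theorem}\label{thm:class}
To each label one can assign a family $T^{c,\cJ}(r)\in\Sol(r)$, analytic in $r\in(0,\infty)$ and with $c_-=c$, such that:
\begin{enumerate}[label=\roman*)]
\item For every $r>0$, the map $(c,\cJ)\mapsto T^{c,\cJ}(r)$ is a bijection from the set of labels onto $\Sol(r)$.
\item Fix a label and let $\theta_{a,J}$ solve \eqref{BY}. There is $\kappa>0$ such that, as $r\to\infty$ and uniformly in $\theta\in\R$,
\begin{align*}
t_a(\theta-\tfrac{i\pi}2)&=c_a\exp\Big(i\sum_b\sum_{K\in\cJ_b}\chi_{ab}(\theta-\theta_{b,K})\Big)+O(e^{-\kappa r})\ ,\\
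E_\pm&=\sum_a\sum_{J\in\cJ_a}m_a\,e^{\pm\theta_{a,J}}+O(e^{-\kappa r})\ .
\end{align*}
\end{enumerate}
The assignment commutes with the diagram automorphisms which preserve the signs $\eps_a$.
\end{theorem}

So as the volume varies, solutions never merge, never become complex, and never escape to or arrive from infinity. By the last statement, the solutions invariant under an automorphism correspond to the invariant labels. This classifies the solutions for the diagrams $B$, $C$, $F$, $G$ and for the tadpoles $A_{2N}/\Z_2$ as well.

The first tadpole is the Yang--Lee model. Here $T_1=T_2=Y$ and $m=1$, and the problem reads
\begin{equation}\label{eq:YL}
Y(\theta+\tfrac{i\pi}3)\,Y(\theta-\tfrac{i\pi}3)=1+Y(\theta)\ .
\end{equation}
The only invariant sector is $c=1$, so a label is a set $J_1<\dots<J_k$ in $\Z+\frac12$. The integers $n_j=J_j+j-\frac12$ are subject only to $n_{j+1}\ge n_j+2$. As usual we halve the $A_2$ values of $E_\pm$ in this model, so that $\log Y=r\cosh\theta-2\sqrt3\,E_\pm e^{\mp\theta}+\dots$

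\begin{theorem}\label{thm:YL}
For every $r>0$, the entire solutions of \eqref{eq:YL} with the asymptotics of Definition~\ref{def:sol} are real on $\R$, and are in bijection with the finite sets $\{n_j\}\subset\Z$ containing no two consecutive integers. Along the branch belonging to $\{n_j\}$,
$$\lim_{r\to0}\frac{rE_\pm}{4\pi}=\sum_{\pm n_j>0}|n_j|\ +\ \begin{cases}-\frac1{60}&\text{if } 0\notin\{n_j\}\ ,\\ \phantom{-}\frac{11}{60}&\text{if } 0\in\{n_j\}\ .\end{cases}$$
\end{theorem}

If $\Delta_\pm$ denote these limits, then summing $q^{\Delta_+}\bar q^{\Delta_-}$ over all solutions gives
$$\Big|\sum_{k\ge0}\frac{q^{k^2-1/60}}{(1-q)\cdots(1-q^k)}\Big|^2+\Big|\sum_{k\ge0}\frac{q^{k^2+k+11/60}}{(1-q)\cdots(1-q^k)}\Big|^2\ ,$$
the torus partition function of $\mathcal M(2,5)$.

\begin{remark}
For $A_2$ and for the Yang--Lee model the T-system and the Y-system coincide. In general the T-functions are needed to tell the states apart. For $A_3$ with $\eps_a=1$, for example, exchanging $T_1$ and $T_3$ does not change the $Y_a$. We do not claim that in higher rank every entire solution of the Y-system comes from \eqref{T}.
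\end{remark}

\subsubsection*{Background on excited states}

The thermodynamic Bethe ansatz goes back to \cite{YY,Za1}, and the Y-system to \cite{Za2}; see \cite{KNS} for a survey of T- and Y-systems. Excited states have been obtained from lattice models \cite{KP}, from the functional equations of the field theory \cite{BLZ}, and by analytic continuation in $r$ \cite{DT}. The Yang--Lee spectrum of Theorem~\ref{thm:YL}, with its Rogers--Ramanujan combinatorics, is the one predicted by Bajnok, el Deeb and Pearce \cite{BDP}. These works take the pattern of zeros as an input, supported by numerics. Higher terms of the small-volume expansion of the lowest levels were recently computed in \cite{Ta,Ba}.

The rigorous results known to us treat the ground state \cite{HR}, or other models in an asymptotic regime, such as long XXZ chains \cite{Ko} and the quantum KdV model at large momentum \cite{CM}. For fixed $r$ and unknown zeros there is no small parameter. Nor is the pattern of zeros fixed: already for the first excited Yang--Lee state, two zeros collide at a finite volume \cite{BLZ}.

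Our proof replaces the zeros far from the origin by real inhomogeneities and closes the line up to a circle. The resulting periodic problem has finitely many solutions. When the inhomogeneities are spread out evenly, a small parameter does appear, for all solutions at once, and arguments of Yang--Yang type \cite{YY} show that they are real. Next we attach a sign to each real solution. Solutions could leave the real locus only by cancelling their signs, and all signs turn out to be $+1$. Proving reality by comparing a real degree with a complex one is the strategy of Levinson and Purbhoo for the Shapiro--Shapiro conjecture \cite{LP}. A related reality theorem for discrete Wronskians was obtained from the XXX chain in \cite{MTV}. Finally, reality itself becomes an a priori estimate, through a maximum principle in the complex $r$-plane. This lets us follow every solution to $r=\infty$.

\subsubsection*{Structure of paper}

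Section~\ref{sec:strip} collects facts about difference equations. Section~\ref{sec:per} proves reality for the periodic problem, and Section~\ref{sec:mass} transfers it to $\Sol(r)$, which gives Theorem~\ref{thm:real}. Theorem~\ref{thm:class} is proved in Section~\ref{sec:class} and Theorem~\ref{thm:YL} in Section~\ref{sec:UV}. Section~\ref{sec:out} lists open questions.

\section{Difference equations in a strip}\label{sec:strip}

From now on all functions are written in the variable $u$ defined by
$$\theta=\gamma(u-i)-\tfrac{i\pi}2\ .$$
The line in Theorem~\ref{thm:real} is the real $u$-axis, and a function is called \textsl{real} if it is real there. We put $g^\pm(u)=g(u\pm i)$ and $g^{++}(u)=g(u+2i)$. By $\Sb_w$ we denote the strip $|\Im u|<w$, and by $H_w$ the Banach space of bounded holomorphic maps $\Sb_w\to\C^N$. Products and inequalities of vectors are meant componentwise. The letters $C$ and $\kappa$ denote positive constants which may change from line to line.

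We need the slightly more general system
\begin{equation}\label{eq:Tf}
T_a^+T_a^-=1+Y_a\ ,\qquad Y_a=f_a\prod_{b\sim a}T_b\ ,
\end{equation}
where $f_a$ is real and holomorphic on $\Sb_2$ and $f_a^+f_a^-=1$. The case $f_a=\eps_a$ is \eqref{T}. Since $T_a$ divides $Y_b$ for $b\sim a$, solutions satisfy
\begin{equation}\label{eq:YY}
Y_a^+Y_a^-=\prod_{b\sim a}T_b^+T_b^-=\prod_{b\sim a}(1+Y_b)\equiv1\mod T_a\ .
\end{equation}

\subsection{Kernels}

Let $s(u)=1/(4\cosh\frac{\pi u}2)$. For $|\lambda|<\frac\pi2$ one has $\int s(u)e^{\lambda u}du=1/(2\cos\lambda)$.

\begin{lemma}\label{lem:s}
Let $0\le\lambda<\frac\pi2$ and $0<y<1$.
\begin{enumerate}[label=\roman*)]
\item Let $g$ be holomorphic near the half-strip $\Re u\ge U$, $|\Im u|\le1$, with $|g|\le Ae^{\lambda(\Re u-U)}$. Then for $\Re u\ge U$ and $|\Im u|\le y$,
$$g(u)=\int_U^\infty s(u-v)\,(g^++g^-)(v)\,dv+O\big(Ae^{-\pi(\Re u-U)/2}\big)\ .$$
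\item For $w>0$, the map $g\mapsto g^++g^-$ is an isomorphism $H_{1+w}\to H_w$ with inverse $s\,*$.
\item If $g$ is holomorphic near $\overline\Sb_1$ and $\log|g|\le Ce^{\lambda|u|}$, then $\log|g|\le s*\log|g^+g^-|$ on $\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part i) is Cauchy's formula with the kernel $\frac\pi2/\sinh\frac{\pi(v-u)}2$; the error comes from the vertical side. Injectivity in ii) follows as $U\to-\infty$. For $e\in H_w$, shifting the contour continues $g=s*e$ to $\Sb_{1+w}$ and bounds it on smaller strips. The residue theorem gives $g^++g^-=e$, and this bounds $g$ on the whole strip. Part iii) is Poisson's inequality.
\end{proof}

On bounded functions $\R\to\C^N$ with the norm $\max_a\|g_a\|_\infty/m_a$, the operator $s*G$ has norm $\cos\gamma<1$. Hence $\Phi=s+s*sG+\dots\ge0$, and
\begin{equation}\label{eq:inv}
(1-s*G)^{-1}=1+G\Phi\,*\ .
\end{equation}
On an eigenvector of $G$ with eigenvalue $2\cos\gamma'$, the matrix $\Phi(u)$ acts by the factor $\sinh((\pi-\gamma')u)/(2\sin\gamma'\sinh\pi u)$, see \cite[Sec.\,2.1]{HR}. The values $\gamma'$ lie in $\{\gamma,2\gamma,\dots,\pi-\gamma\}$, and $\gamma$ is simple. Therefore
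\begin{equation}\label{eq:Phi}
\Phi(u)=\frac{m\,m^{\mathsf T}}{2|m|^2\sin\gamma}\,e^{-\gamma|u|}+O(e^{-2\gamma|u|})\ .
\end{equation}

\subsection{Bounds and analytic continuation}

\begin{lemma}\label{lem:bound}
Let $T$ solve \eqref{eq:Tf} on the line $\Im u=y$ and be bounded there, and let $T(\cdot+iy)$ satisfy the assumptions of Lemma~\ref{lem:s}\,iii). Then $\sup|T|$ on this line is bounded in terms of $G$ and of $\sup|f|$ on the line.
\end{lemma}

\begin{proof}
With $M_a=\log^+\sup|T_a|$, Poisson's inequality gives $(2-G)M\le\log(1+\sup|f|)$. The matrix $(2-G)^{-1}$ has positive entries.
\end{proof}

Put $\Omega=\C$ if $f$ is constant, and $\Omega=\Sb_3$ otherwise.

\begin{lemma}\label{lem:ext}~
\begin{enumerate}[label=\roman*)]
\item Let $\frac12<w<1$. Let $T$ be holomorphic on $\Sb_{1+w}$, with no component identically zero, and solve \eqref{eq:Tf} on $\Sb_w$. If $T_a$ divides $1+Y_a^+$ on $\overline\Sb_{1-w}$ for all $a$, then $T$ extends to a holomorphic solution on $\Omega$.
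\item Suppose solutions on $\Omega$ converge locally uniformly, together with their coefficients $f$, on a horizontal strip of height greater than $2$. If no component of the limit vanishes identically, they converge locally uniformly on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Continue upwards, one unit at a time, by $T_a^{++}=(1+Y_a^+)/T_a$. Zeros of $T_a$ in $\overline\Sb_{1-w}$ cause no poles, by assumption. Near a zero with $\Im u>1-w$ we already know $1+Y_a^-=T_a\,T_a(\cdot-2i)$. So $Y_a^-\equiv-1$, and by \eqref{eq:YY} also $Y_a^+\equiv-1$ modulo $T_a$. The continuation downwards is symmetric, because \eqref{eq:YY} gives $Y_a^-\equiv-1$ on $\overline\Sb_{1-w}$. In ii), the same formula gives convergence away from a discrete set, and the maximum principle does the rest.
\end{proof}

\subsection{Blaschke products}

The function $\beta(u)=\tanh\frac{\pi u}4$ satisfies
\begin{equation}\label{eq:beta}
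\beta^+\beta^-=1\ ,\qquad|\beta|<1\ \text{ on }\Sb_1\ ,\qquad(\log\beta^\pm)'=\mp2\pi i\,s\ .
\end{equation}
Put $b_z(u)=\beta(z-u)$ if $\Re z\ge0$, and $b_z(u)=\beta(u-z)$ otherwise. A \textsl{Blaschke product} is a product $B=\pm\prod_zb_z$ over a multiset in $\Sb_1$ having $O(e^{\gamma R})$ points with $|z|\le R$. It converges because $\gamma<\frac\pi2$, and $B^+B^-=1$. If the multiset is $L$-periodic with $n$ points per period, then $B(u+L)=(-1)^nB(u)$. When zeros are moved, the sign is chosen so that $B$ varies continuously.

\begin{lemma}\label{lem:phi}
Let $B_1,\dots,B_N$ be Blaschke products with real zeros. Suppose that $|f_a\prod_{b\sim a}B_b|\le\delta$ on $\Sb_{1/2}$, and that this remains true under all complex displacements of the zeros by less than $\frac14$. If $\delta$ is small, depending only on $G$, then for each such displacement the equation
$$\varphi_a=s*\log\Big(1+f_a\prod_{b\sim a}B_be^{\varphi_b}\Big)$$
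has a unique solution in the unit ball of $H_{1/2}$. It has norm $O(\delta)$ in $H_{3/2}$, and it is $O(\delta)$-Lipschitz, for the supremum norm, in displacements of size at most $\frac18$. For real zeros $\varphi$ is real, and $\Re\varphi_b^+(x)=0$ at every zero $x$ of $B_a$ with $a\sim b$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:s}\,ii) the right hand side is a contraction, holomorphic in the displacements. The Lipschitz bound is Cauchy's estimate. Finally $2\Re\varphi_b^+(x)=\varphi_b^+(x)+\varphi_b^-(x)=\log1$.
\end{proof}

\section{Reality of solutions to a periodic T-system}\label{sec:per}

In this section all functions, including the elements of $H_w$, have a real period $L\ge1$. Each $f_a$ is a Blaschke product with a positive even number of zeros per period, all real. A \textsl{periodic solution} is a solution of \eqref{eq:Tf} which is holomorphic on $\Sb_3$. In Sections~\ref{sec:fred} and~\ref{sec:sign} we define non-degeneracy, and a sign $\sigma(T)$ for real non-degenerate solutions. The aim is:

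\begin{proposition}\label{prop:per}
There is $\rho_0$, depending only on $G$, with the following property. If each $f_a$ has at least $\rho_0L$ zeros per period, then every periodic solution is real and non-degenerate, and has $\sigma(T)=1$.
\end{proposition}

\subsection{A Fredholm formulation}\label{sec:fred}

Let $T$ be holomorphic near $\overline\Sb_{15/8}$. We call $w\in(\frac12,\frac78)$ \textsl{admissible} for $T$ if no $T_a$ vanishes on the lines $|\Im u|=1\pm w$. Let $A(T)$ be the direct sum over $a$ of the spaces of holomorphic functions on $\Sb_{1-w}$ modulo $T_a$. These finite-dimensional spaces form a vector bundle as $T$ varies. Local coordinates of the class of $g$ are the integrals $\frac1{2\pi i}\oint u^jg_a/T_a\,du$ around the zeros in a period. Put
\begin{equation}\label{eq:F}
R=\frac{Y^+-Y^-}{2i}\ ,\qquad\cF(T)=\big(T^+T^--1-Y\,,\ R\bmod T\big)\in H_w\oplus A(T)\ .
\end{equation}
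A solution has $Y_a^\pm\equiv-1\bmod T_a$, so it is a zero of $\cF$. Conversely, a zero of $\cF$ has $(Y_a^+)^2\equiv1$ by \eqref{eq:YY}. If it is close in $H_{1+w}$ to a solution, then $Y_a^+\equiv-1$, and it is a solution by Lemma~\ref{lem:ext}.

For a variation $v\in H_{1+w}$ of $T$, write $\dot Y$ and $\dot R$ for the variations of $Y$ and $R$, and put $D_Tv=v^+T^-+T^+v^-$. At a solution, the derivative of $\cF$ is
$$\Lambda v=(D_Tv-\dot Y,\ Qv)\ ,\qquad Qv=\dot R-vR/T\bmod T\ .$$
The solution is \textsl{non-degenerate} if $\Lambda$ is invertible. At any $T$, the derivative of $\cF$ differs by a compact operator from
$$M_Tv=(D_Tv,\ v\bmod T)\ .$$

\begin{lemma}\label{lem:index}
If $w$ is admissible, then $M_T$ is Fredholm of index zero. The same holds without periodicity if each $T_a$ tends to $\pm1$ at the ends of $\overline\Sb_{1+w}$.
\end{lemma}

\begin{proof}
We have $M_T(Tg)=(T^+T^-(g^++g^-),0)$. So $M_T$ maps $TH_{1+w}$ isomorphically onto $T^+T^-H_w\oplus0$. The codimension of either subspace is the number of zeros of $T$ in $\Sb_{1+w}$.
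\end{proof}

We use the Lyapunov--Schmidt reduction in the following form. At a solution $T^0$, choose $d=\dim\ker\Lambda$ vectors $e_j$ and a linear map $\ell:H_{1+w}\to\C^d$ such that the \textsl{bordered operator} $(v,\lambda)\mapsto(\Lambda v-\sum\lambda_je_j,\ell v)$ is invertible. Solving $\cF(T)=\sum\lambda_je_j$ and $\ell(T-T^0)=\zeta$ defines a holomorphic germ $\lambda=F(\zeta)$ on $\C^d$ with $F'(0)=0$. Its zeros are the solutions near $T^0$. We call $F$ the \textsl{reduced map}. If $T^0$ is real, we make real choices.

\begin{lemma}\label{lem:percompact}
As the zeros of $f$ range over a compact set, the periodic solutions form a compact set for locally uniform convergence. For fixed $f$ there are finitely many.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bound} the solutions are locally bounded on $\Sb_2$. A limit cannot have $T_a=0$ identically, since $T_a^+T_a^-=1$ at the zeros of $f_a$. Compactness follows from Lemma~\ref{lem:ext}\,ii).

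Suppose there are non-isolated solutions, and choose one which maximises $\sum_a\int_0^1|T_a|^2du$ among them. The zero set of $F$ is analytic, so a non-constant holomorphic disc of solutions passes through it. This contradicts the maximum principle.
\end{proof}

\subsection{The sign of a real solution}\label{sec:sign}

In this subsection the spaces consist of real functions. Let $\Lambda_t$, $0\le t\le1$, be a path of Fredholm operators of index zero with invertible endpoints. Choose a finite-dimensional subspace $W$ of the target which is transversal to all $\Lambda_t$, and trivialise the bundle $\Lambda_t^{-1}W$. The \textsl{parity} of the path is the product of the signs of $\det(\Lambda_t:\Lambda_t^{-1}W\to W)$ at $t=0$ and $t=1$. It is independent of the choices, homotopy invariant, and multiplicative under concatenation \cite{FP}.

\begin{lemma}\label{lem:sign}
Non-degeneracy of a real solution does not depend on $w$. There is a sign $\sigma(T)$, defined for real non-degenerate solutions and independent of $w$, with the following property. Let $T_t$ be a path of real functions on $\Sb_2$ with a common admissible $w$, joining two such solutions, possibly for different $f$. Let $\Lambda_t=M_{T_t}+\text{compact}$ be a path joining their linearisations. Then its parity is $\sigma(T_0)\sigma(T_1)$.
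\end{lemma}

\begin{proof}
Call a real function $T$ \textsl{generic} if no component has two zeros in $\Sb_{15/8}$ which differ by $2i$. In particular it has no zeros on $|\Im u|=1$. Let $2n(T)$ be the total number of its zeros in $\Sb_1$ per period, which is even.

\medskip\noindent$\bullet$ {\em For generic $T$ the operator $M_T$ is invertible, and a path $M_{T_t}$ with generic endpoints has parity $(-1)^{n(T_0)+n(T_1)}$:}
By the proof of Lemma~\ref{lem:index} we may pass to the finite-dimensional quotients. There $M_T$ is the direct sum of the identity of $A(T)$ and of the map which sends $v^+\bmod T^+$ to $v^+T^-+T^+v^-\bmod T^+T^-$ on $\Sb_w$. Locally in $T$, this map splits into blocks, one for each cluster of zeros of $T_a^+T_a^-$.

A pair of conjugate non-real clusters gives a complex-linear block. It is invertible when $T_a^+$ and $T_a^-$ have no common zero, and its real determinant is then positive. For a cluster at a real point, write $T_a^+$ as a unit times a monic polynomial $P$ with roots $\xi_1,\dots,\xi_k$. Up to continuously varying isomorphisms, the block is $\alpha\mapsto\alpha\bar P+\bar\alpha P$, from complex polynomials of degree $<k$ to real polynomials of degree $<2k$. Its determinant is a non-zero constant times the resultant of $P$ and $\bar P$, that is, a non-zero constant times
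$$\prod_j\Im\xi_j\ \prod_{j<l}|\xi_j-\bar\xi_l|^2\ .$$
A root with $\Im\xi_j<0$ corresponds to a conjugate pair of zeros of $T_a$ inside $\Sb_1$, and a root with $\Im\xi_j>0$ to a pair outside. So $(-1)^{n(T)}$ times the determinant has a constant sign on the generic elements, which are dense, of a neighbourhood of any $T$. This proves the claim.

\medskip\noindent$\bullet$ {\em Definition of $\sigma$:}
Let $T$ be a real non-degenerate solution. Moving the zeros with $|\Im u|\ge1$ slightly gives a generic $T'$ close to $T$ with the same zeros in $\Sb_{1/2}$. Put $S_t=(1-t)T'+tT$ and
\begin{equation}\label{eq:path}
\Lambda^w_tv=\big(D_{S_t}v-t\dot Y,\ (1-t)v+t\,Qv\big)\ .
\end{equation}
This path joins $M_{T'}$ to $\Lambda$. Define $\sigma(T)$ as $(-1)^{n(T')}$ times its parity. The compact operators form a convex set. So the first step shows that $\sigma(T)$ is independent of $T'$, and has the stated property for each fixed $w$.

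\medskip\noindent$\bullet$ {\em Independence of $w$:}
Let $w<w'$ be admissible. Then $A_w(T)=A_{w'}(T)\oplus A^*$. Here $A^*$ is the \emph{complex} vector space belonging to the zeros with $w-1<\Im u<w'-1$; the data at the conjugate zeros are fixed by reality. Let $\hat\Lambda_t$ be $\Lambda_t^w$ with its $A^*$-component replaced by $S_t^{++}v-t\dot Y^+\bmod T$. Define an injective map
$$\iota:H_{w'}\oplus A_{w'}\to H_w\oplus A_{w'}\oplus A^*\ ,\qquad\iota(e,\alpha)=(e,\ \alpha,\ e^+\bmod T)\ .$$
Since $(D_Sv)^+=v^{++}S+S^{++}v$, we have $\hat\Lambda_t=\iota\Lambda_t^{w'}$ on $H_{1+w'}$. Conversely, suppose $v\in H_{1+w}$ and $\hat\Lambda_tv=\iota(e,\alpha)$. Then $v^{++}=(e^++t\dot Y^+-S_t^{++}v)/S_t$ has no poles below $\Im u=w'-1$, so $v\in H_{1+w'}$. Thus $\hat\Lambda_t^{-1}(\iota W)=(\Lambda_t^{w'})^{-1}W$ for every $W$. As both operators have index zero, $\iota W$ is transversal if $W$ is. So the two paths have the same kernels and the same parity.

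It remains to compare $\hat\Lambda_t$ with $\Lambda_t^w$. At $t=0$ they differ by multiplication by $(T')^{++}$ on $A^*$, which is invertible and complex-linear. For $t=1$ put $Q_\pm v=\dot Y^\pm-v(1+Y^\pm)/T$. Then $2iQ=Q_+-Q_-$, and the $A^*$-component of $\hat\Lambda_1$ is $-Q_+$. Linearise the identity $Y_a^+Y_a^-=\prod_{b\sim a}T_b^+T_b^-$ modulo $T_a$, using $Y^+Y^--1=(1+Y^+)(1+Y^-)-(1+Y^+)-(1+Y^-)$. This gives $-(Q_+v+Q_-v)_a\equiv\sum_{b\sim a}(D_Tv-\dot Y)_b$. Hence
$$-(Q_+v)_a\equiv-i\,(Qv)_a+\tfrac12\sum_{b\sim a}(D_Tv-\dot Y)_b\ .$$
So at both ends the two operators differ by an automorphism of the target which changes only the $A^*$-component and is complex-linear on $A^*$. These automorphisms form a connected group. In between, the operators differ only in their $A^*$-components. The parities are therefore equal.
\end{proof}

We also need a fact from singularity theory.

\begin{lemma}\label{lem:EL}
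Let $F$ be a real holomorphic germ on $(\C^d,0)$ with an isolated zero at $0$. Suppose that, near $0$, it is a uniform limit of real holomorphic maps $F_n$ whose zeros are all real and simple, with Jacobians of one sign for each $n$. Then $F'(0)$ is invertible.
\end{lemma}

\begin{proof}
Let $k\ge1$ be the multiplicity of the zero. For large $n$ the map $F_n$ has exactly $k$ zeros near $0$. So the local degree of $F$ on $\R^d$ is $\pm k$. By the theorem of Eisenbud and Levine \cite{EL}, this degree is the signature of a form $(p,q)\mapsto\lambda(pq)$, with $\lambda$ linear, on the $k$-dimensional real local algebra of $F$. If $k>1$, this algebra contains $p\neq0$ with $p^2=0$, and the form is not definite. Hence $k=1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:per}}

\noindent$\bullet$ {\em Reality for equidistant zeros:}
Suppose the zeros of each $f_a$ are equidistant. Then $|f|\le\delta:=e^{-\kappa\rho_0}$ on $\Sb_{7/8}$. In this step and the next, constants depend only on $G$. By Lemma~\ref{lem:bound}, every solution has $|T|\le C$ on $\Sb_1$, and so $Y=O(\delta)$ on $\Sb_{7/8}$. By \eqref{eq:Tf}, all zeros of $T_a$ in $\Sb_{15/8}$ lie in $\overline\Sb_{1/8}$. Let $B_a$ be a Blaschke product with these zeros, and put $\varphi=s*\log(1+Y)$. The quotient $g=T_a/(B_ae^{\varphi_a})$ has no zeros and satisfies $g^+g^-=1$. It thus extends to a bounded entire function, and $g=\pm1$. So we may write $T=Be^\varphi$, with $\varphi$ as in Lemma~\ref{lem:phi}.

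Among the zeros of all $B_a$, let $x$ have the largest $|\Im x|$. Say $B_a(x)=0$ and $\Im x=y\ge0$; the case $y\le0$ is symmetric. By \eqref{eq:beta} we have $\log|f_a^+(x)|\ge\kappa\rho_0y$ and $|B_b^+(x)|\ge1$. Comparing with the configuration of real parts, Lemma~\ref{lem:phi} gives $|\Re\varphi_b^+(x)|\le C\delta y$. Since $Y_a^+(x)=-1$, we get $0\ge(\kappa\rho_0-C\delta)y$. For large $\rho_0$ this forces $y=0$. So all zeros are real, and $T$ is real. The zeros are simple, because $T_a$ divides $1+Y_a^+$ and $\Im(\log Y_a^+)'\le-\kappa\rho_0+C\delta<0$ on $\R$.

\medskip\noindent$\bullet$ {\em The sign for equidistant zeros:}
Take $w=\frac58$. Describe a variation $v$ by $\dot\varphi\in H_{1+w}$ and by the displacements $\dot x_j=-v_a(x_j)/T_a'(x_j)$ of the zeros. Then $D_Tv=(1+Y)(\dot\varphi^++\dot\varphi^-)$, and Cauchy's estimate gives $\|\dot Y\|\le C\delta(\|\dot\varphi\|+\|\dot x\|_\infty)$. The value $(Qv)_a(x_j)$ is the total variation of $\frac i2\log(Y_a^+/Y_a^-)$ at the moving point $x_j$. By \eqref{eq:beta} it equals $(K\dot x)_j+O(\|\dot\varphi\|)$, where
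$$(K\dot x)_j=\Big(2\pi\sum_zs(x_j-z)+O(\delta)\Big)\dot x_j+2\pi\sum_ks(x_j-x_k)(\dot x_j-\dot x_k)\ .$$
Here $z$ runs over the zeros of $f_a$, and $x_k$ over those of the $B_b$ with $b\sim a$. The matrix $K$ has a positive diagonal which dominates by a margin $\kappa\rho_0$. Hence $\det K>0$.

Multiply $\dot Y$ and the term $O(\|\dot\varphi\|)$ by $t\in[0,1]$. A kernel vector of the resulting operator has $\|\dot\varphi\|\le C\delta\|\dot x\|_\infty$ and $\kappa\rho_0\|\dot x\|_\infty\le C\|\dot\varphi\|$, so it vanishes. Thus $\Lambda$ is joined to $(D_Tv,K\dot x)$ through invertible operators. On the other hand $M_Tv=(D_Tv,\,(-T_a'(x_j)\dot x_j)_j)$, and $T$ is generic. So the parity of \eqref{eq:path} is the sign of $\prod_j(-T_a'(x_j))$. The derivative alternates in sign along the zeros of each component, so this sign is $(-1)^{n(T)}$. Therefore $\sigma(T)=1$.

\medskip\noindent$\bullet$ {\em Arbitrary real zeros:}
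The positions of the zeros of $f$ form a connected set. Consider the subset on which the proposition holds. It is non-empty. It is open by Lemma~\ref{lem:percompact}, the implicit function theorem and Lemma~\ref{lem:sign}.

To see that it is closed, let $f^{(n)}$ belong to it and tend to $f$, and let $T$ be a solution for $f$. It is an isolated zero of its reduced map $F$, and such zeros persist under holomorphic perturbations. So $T$ is a limit of solutions for $f^{(n)}$, and is real. The zeros of the reduced maps $F_n$ for $f^{(n)}$ are real and simple. Along the segment joining two of the corresponding solutions, the bordered derivative of $\cF$ stays invertible. So the parity of this path of derivatives is the product of the signs of the two Jacobians of $F_n$. By Lemma~\ref{lem:sign} the parity is $1$. Lemma~\ref{lem:EL} and $F'(0)=0$ now force $d=0$. Thus $T$ is non-degenerate, and $\sigma(T)=1$ by Lemma~\ref{lem:sign}. \qed

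\section{Solutions with massive asymptotics}\label{sec:mass}

We return to \eqref{T}. Fix $\eta=\frac1{100}$, and extend Definition~\ref{def:sol} to $r$ in the wedge
$$W=\{r\in\C^\times\,|\ |\arg r|\le\gamma\eta\}\ .$$
Let $\cS$ be the set of pairs $(r,T)$ with $r\in W$ and $T\in\Sol(r)$. Convergence in $\cS$ means convergence of $r$ and $E$ and locally uniform convergence of $T$. A \textsl{disc} in $\cS$ is a family in which $r$, $T$ and $E$ depend holomorphically on one complex parameter.

\begin{proposition}\label{prop:mass}
Let $(r_0,T^0)\in\cS$, with $r_0$ in the interior of $W$.
\begin{enumerate}[label=\roman*)]
\item $T^0$ is isolated in $\Sol(r_0)$, and it lies on a disc on which $r$ is not constant.
\item If $r_0>0$, then $T^0$ is real, and a neighbourhood of $(r_0,T^0)$ in $\cS$ is a disc parametrised by $r$.
\end{enumerate}
\end{proposition}

\subsection{Asymptotics}

Let $\eta<\eta'\le2\eta$; constants may depend on $\eta'$. Put $p(u)=r\cosh\theta=-ir\sinh\gamma(u-i)$, so that $t=Te^{-\mu p}$ and
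\begin{equation}\label{eq:t}
t_a^+t_a^-=d_a+\eps_a\prod_{b\sim a}t_b\ ,\qquad d_a=e^{-m_ap}\ .
\end{equation}
For $r\in W$ and $u=x+iy$ we have
\begin{equation}\label{eq:p}
\Re p\ge\kappa|r|\cosh\gamma x\qquad\text{if }\ 1+\eta'\le y\le h+1-\eta'\ ,
\end{equation}
and $\Re p\le-\kappa|r|\cosh\gamma x$ if $|y|\le1-\eta'$.

\begin{lemma}\label{lem:asy}
Let $(r,T)\in\cS$. The following holds as $\Re u\to\pm\infty$.
\begin{enumerate}[label=\roman*)]
\item The expansion \eqref{eq:E} is valid for $\eta'\le\Im u\le h+2-\eta'$, and $c_\pm$ are sectors.
\item On $\Sb_{2-\eta'}$ we have $\log|T|\le Ce^{\gamma|u|}$, and on $\Sb_{1-\eta'}$ we have $\log|T|\le-\kappa e^{\gamma|u|}$. The distant zeros of $T_a$ in $\Sb_{2-\eta'}$ are simple. There is one for each large $\pm J$ with $e^{2\pi iJ}=-c_{a,\pm}^2$, and it satisfies
\begin{equation}\label{eq:zeros}
m_ar\sinh\gamma x=2\pi J+O(e^{-\gamma|x|})\ .
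\end{equation}
\item If $B_a$ is a Blaschke product formed with all but finitely many of these zeros, then $T_a/B_a$ tends exponentially fast to $1$ or $-1$, uniformly on $\overline\Sb_{15/8}$.
\end{enumerate}
The estimates are uniform on families for which $r$ stays in a compact set and the bounds of Definition~\ref{def:sol} are uniform.
\end{lemma}

\begin{proof}
We treat $\Re u\to+\infty$.

i) By \eqref{eq:t} and \eqref{eq:p}, boundedness of $\log|t|$ for large $\Re u$ spreads step by step to every closed substrip of $\eta<\Im u<h+2-\eta$. So $g=t'/t$ is bounded there as well. On a line as in \eqref{eq:p}, the function $g^++g^--Gg=(\log(1+1/Y))'$ decays faster than any exponential. Let $\tilde g$ be the restriction of $g$ to this line, set to zero for $\Re u<U$, with $U$ large. Lemma~\ref{lem:s}\,i) gives $\tilde g=s*G\tilde g+k$ with $k=O(e^{-\pi|\Re u-U|/2})$. By \eqref{eq:inv}, \eqref{eq:Phi} and $\frac\pi2\ge\frac32\gamma$,
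$$g=\mathrm{const}\cdot m\,e^{-\gamma u}+O(e^{-5\gamma|u|/4})\ .$$
By Montel's theorem the constant is the same on all these lines. Integration gives \eqref{eq:E}. Equation \eqref{eq:t} extends it by one unit in both directions and shows that $c_+$ is a sector.

ii) On $\Sb_{1-\eta'}$ we have $T_a=(1+Y_a^+)/T_a^{++}$, and by i)
$$Y_a^+=c_{a,+}^2\exp\big(-im_ar\sinh\gamma u+O(e^{-\gamma|u|})\big)\ .$$
This gives $|T_a|\le C(|e^{-\mu_ap^{++}}|+|e^{\mu_ap}|)$, and hence the decay. Rouch\'e's theorem gives the zeros, for which $|\Im x|\le\eta+o(1)$. The rest of $\Sb_{2-\eta'}$ is covered by i) and by $T^-=(1+Y)/T^+$.

iii) Put $V=T_a/B_a$ and $g=V'/V$. For large $\Re u$, the function $g$ is holomorphic in $\Sb_{2-3\eta}$, and is $O(e^{\gamma|u|})$ for $|\Im u|\ge\frac14$. It is $O(e^{2\gamma|u|})$ on vertical segments midway between consecutive zeros. By Phragm\'en--Lindel\"of it is $O(e^{\gamma|u|})$ throughout. Now $g^++g^-=(\log(1+Y_a))'$ decays faster than any exponential. Lemma~\ref{lem:s}\,i), applied around the lines $|\Im u|<1-3\eta$, gives $g=O(e^{-\pi|u|/2})$. So $V$ has a limit, and its square is $1$.
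\end{proof}

The following converse will be used to recognise elements of $\Sol(r)$.

\begin{lemma}\label{lem:crit}
There is $\delta_0>0$ with the following property. Let $r\in W$, and let $T$ be an entire solution of \eqref{T} which is bounded on $\Sb_{1/2}$. Suppose there are sectors $c_\pm$ with $|t-c_\pm|\le\delta_0$ for $\frac14\le\Im u\le\frac74$ and large $\pm\Re u$. Then $T\in\Sol(r)$, and $c_\pm$ are the constants in \eqref{eq:E}.
\end{lemma}

\begin{proof}
By the assumption and \eqref{eq:t}, far out on both lines $|\Im u|=\frac14$ we have $|t^{++}-c_\pm|\le C\delta_0$. On $\Sb_{1/2}$, the holomorphic function $t^{++}=(1+Y^+)e^{-\mu p^{++}}/T$ is a quotient of bounded functions, as one sees by multiplying numerator and denominator by $e^{-C\cosh\gamma u}$. Hence $\log|t^{++}|\le Ce^{\pi|u|}$ on $\Sb_{1/4}$. As $\pi<2\pi$, Phragm\'en--Lindel\"of applies on $\Sb_{1/4}$ and gives $|t^{++}-c_\pm|\le2C\delta_0$ far out in this strip. So $\log|t|$ is bounded far out in $\frac14\le\Im u\le\frac94$, and \eqref{eq:t} spreads this upwards. The last claim holds because there are only finitely many sectors.
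\end{proof}

\subsection{A priori estimates}

\begin{lemma}\label{lem:apriori}
Let $r_1>0$. There is $C$ such that all $(r,T)\in\cS$ with $|r|\ge r_1$ satisfy:
\begin{enumerate}[label=\roman*)]
\item $\log|t|\le Ce^{-\gamma|x|}$ on the lines in \eqref{eq:p}, and $|\arg(E_\pm+C)|\le\gamma\eta'$.
\item $\displaystyle\int_x^{x+1}\min\big(\log^+|1/t_a(v+\tfrac32i)|\,,\,|r|\big)\,dv\le C(1+|E|)\,e^{-\gamma|x|}$ for all real $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
i) On such a line put $A=\Phi*|d|$, so that $A=s*(|d|+GA)$ and $0\le A\le Ce^{-\gamma|x|}$. Poisson's inequality gives
\begin{equation}\label{eq:poisson}
\log|t|\le s*\log\big(|d|+e^{G\log|t|}\big)\le s*\big(|d|+G\log^+|t|\big)\ .
\end{equation}
By \eqref{eq:inv}, $\log^+|t|\le A$. Comparing with \eqref{eq:E}, we find $\Re(E_\pm e^{i\vartheta})\ge-C$ for $|\vartheta|\le\frac\pi2-\gamma\eta'$. This is the cone condition. It also gives $|E_\pm|\le C(1+|E|)$.

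ii) On the line $\Im u=\frac32$ put $P=\min(A-\log|t|,\lambda m)\ge0$, where $\lambda=\kappa|r|/4$ with $\kappa$ from \eqref{eq:p}. Then $|d|e^{GP}\le d':=\exp(-\frac12\kappa m|r|\cosh\gamma x)$. The first inequality in \eqref{eq:poisson} gives $\log|t|\le s*(GA-GP+d')$, and so $A-\log|t|\ge s*(GP-d')$. Also $\lambda m\ge s*GP$. Hence $k:=P-s*(GP-d')$ is non-negative, and
$$P+\Phi*d'=k+G\Phi*k\ .$$
Take the scalar product with $m$. On the right, $G\Phi$ becomes a scalar kernel comparable to $e^{-\gamma|x|}$. By \eqref{eq:E}, the left side is at most $C(1+|E|)e^{-\gamma|x|}$ for sufficiently large $|x|$. Fatou's lemma gives $\int e^{\gamma|x|}\,m\cdot k\,dx\le C(1+|E|)$. Inserting this into the same identity yields $\int_x^{x+1}P\le C(1+|E|)e^{-\gamma|x|}$ for all $x$.
\end{proof}

\begin{corollary}\label{cor:compact}
The part of $\cS$ where $r$ lies in a compact set and $\Re E\le M$ is compact. Lemma~\ref{lem:asy} holds uniformly on it.
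\end{corollary}

\begin{proof}
By the cone condition, $|E|$ is bounded on this set. Take any sequence of its elements and translate the functions $t$ by real amounts tending to $\pm\infty$. By Lemma~\ref{lem:apriori}, every limit has modulus at most $1$ on the strip \eqref{eq:p}, and modulus $1$ on $\Im u=\frac32$. So it is a constant of modulus $1$. The strip \eqref{eq:p} contains $|\Im\theta|\le\gamma$ in its interior, so the bounds of Definition~\ref{def:sol} are uniform. Now apply Montel's theorem, Lemma~\ref{lem:ext}\,ii) and the uniformity of \eqref{eq:E}.
\end{proof}

\subsection{Local coordinates}\label{sec:chart}

Fix $(r_0,T^0)$ as in Proposition~\ref{prop:mass}, and an admissible $w\in(\frac34,\frac78)$. For large $U$, list the zeros of $T^0$ in $\Sb_{15/8}$ with $|\Re u|>U$ as $x_k$, where $x_k$ is a zero of the component $a(k)$. Put $V_a^0=T_a^0/\prod_{a(k)=a}b_{x_k}$. After removing at most one zero per component from the list, $V_a^0$ has the same limit $V_a^\infty=\pm1$ at both ends. For $(V,\xi,\tau)$ near $(V^0,0,0)$ in $H_{1+w}\times\ell^\infty\times\C$ put
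\begin{equation}\label{eq:chart}
r=r_0e^{\gamma\tau}\ ,\quad z_k=x_k-\tau\operatorname{sgn}\Re x_k+\frac{\xi_k}{\gamma r_0\cosh\gamma x_k}\ ,\quad T_a=V_a\prod_{a(k)=a}b_{z_k}\ .
\end{equation}
We split \eqref{eq:F} into
$$\cF_0=\big(V^+V^--1-Y\,,\ R\bmod V\big)\ ,\qquad\cF_1=\big(R_{a(k)}(z_k)/m_{a(k)}\big)_k\ .$$

By \eqref{eq:zeros}, the zeros of $T_b^0$ at either end approach a horizontal line, with spacing asymptotic to $2\pi/|m_b\gamma r_0\cosh\gamma x|$. So $\xi$ changes the logarithms of the products in \eqref{eq:chart} by $O(\|\xi\|)$, uniformly for $\frac14\le|\Im u|\le\frac74$. The parameter $\tau$ merely translates the right and left halves of these products. Consequently $Y_{a(k)}^\pm(z_k)$ stays uniformly close to $-1$, and $\cF_1$ is a bounded holomorphic map into $\ell^\infty$. On $\Sb_{7/8}$ every factor $b_{z_k}$ has modulus at most $1$, and the many zeros near $u$ give
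\begin{equation}\label{eq:decay}
|Y|\le Ce^{-|\Re u|}\quad\text{on }\Sb_{7/8}\ .
\end{equation}

At the base point, \eqref{eq:beta} and Lemma~\ref{lem:asy} give, with $a=a(k)$ and as $U\to\infty$,
\begin{equation}\label{eq:dxi}
(\partial_\xi\cF_1\,\dot\xi)_k=(1+o(1))\,\dot\xi_k-\frac1{m_a}\sum_{a(l)\sim a}\frac{2\pi\,s(x_k-x_l)}{\gamma r_0\cosh\gamma x_l}\,\dot\xi_l\ .
\end{equation}
The moduli of the coefficients in the last term form a Riemann sum. It is at most $\frac1{2m_a}\sum_{b\sim a}m_b+o(1)=\cos\gamma+o(1)$. We fix $U$ so large that \eqref{eq:dxi} is strictly diagonally dominant, and solve $\cF_1=0$ for $\xi=\xi(V,\tau)$. Inserting this into $\cF_0$ gives a map $\cF_\infty(V,\tau)$. By \eqref{eq:decay} and Cauchy's estimate, its $V$-derivative is $M_{V^0}$ plus a compact operator. By Lemma~\ref{lem:index} it has a reduced map $F_\infty(\zeta,\tau)$, from a neighbourhood of $0$ in $\C^d\times\C$ to $\C^d$.

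\begin{lemma}\label{lem:chart}
The zeros of $F_\infty$ near $0$ give points of $\cS$, and holomorphic discs of zeros give discs in $\cS$. Every sequence in $\cS$ converging to $(r_0,T^0)$ is eventually given by zeros which converge to $0$.
\end{lemma}

\begin{proof}
A zero gives an entire solution of \eqref{T}, as in Section~\ref{sec:fred}. For $\frac14\le\Im u\le\frac74$ and large $\pm\Re u$, the ratio $T(u)/T^0(u\pm\tau)$ is uniformly close to $1$. So Lemma~\ref{lem:crit} applies, with the $r$ of \eqref{eq:chart} and the sectors of $T^0$. Along a holomorphic disc, the functions $e^{\gamma|x|}\log(t_a(x+\frac32i)/c_{a,\pm})$ are holomorphic. By Lemma~\ref{lem:apriori} their real parts are bounded above. So their limits for $x\to\pm\infty$, which are multiples of $E_\pm$, are holomorphic.

For a convergent sequence, Lemma~\ref{lem:asy} holds uniformly and the sectors are eventually constant. Define $\tau$, $\xi$ and $V$ by \eqref{eq:chart}. Then $\xi_k\to0$ for each $k$, and $\xi_k=O(e^{-\gamma|x_k|})$ uniformly by \eqref{eq:zeros}. So $\|\xi\|\to0$. Similarly $V\to V^0$ in $H_{1+w}$, by Lemma~\ref{lem:asy}\,iii).
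\end{proof}

\subsection{Proofs of Proposition~\ref{prop:mass} and Theorem~\ref{thm:real}}

\noindent{\em Part i):} Suppose $\Sol(r_0)$ has non-isolated points. By Corollary~\ref{cor:compact}, $\Re E$ attains a minimum on the closed set of these points. Among the minimisers choose one which maximises $\sum_a\int_0^1|T_a|^2du$. By Lemma~\ref{lem:chart}, a non-constant disc in $\Sol(r_0)$ passes through it. On this disc $\Re E$ is constant by the minimum principle, and then $T$ is constant by the maximum principle. This is a contradiction. Hence $0$ is an isolated zero of $F_\infty(\cdot,0)$. The zero set of $F_\infty$ is cut out by $d$ equations in $d+1$ variables. So it contains a non-constant disc through $0$, and $\tau$ is not constant on it.

\medskip\noindent{\em Part ii):} Let $r_0>0$ and put $\tau=0$.

\medskip\noindent$\bullet$ {\em Periodic approximations:}
Let $n$ be large and $L=n^2$. Call $x_k$ \textsl{free} if $|\Re x_k|\le n$, and \textsl{frozen} if $n<|\Re x_k|<L/2$. Move these cut-offs by at most one zero per component, so that both numbers are even for each component. Let $B_a^{\rm free}$ be the product of the $b_z$ over the $L$-translates of the free $z_k$. Let $B_a^{\rm fr}$ be the product over the $L$-translates of the points $\Re x_k$ with $x_k$ frozen. For $L$-periodic $V$ put
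$$T_a=V_aB_a^{\rm free}\ ,\qquad f_a=\eps_a\prod_{b\sim a}B_b^{\rm fr}\ .$$
Each $f_a$ has at least $\kappa e^{\gamma L/2}$ zeros per period, so Proposition~\ref{prop:per} applies. Define $\cF_0$ and $\cF_1$ as before, with $k$ running over the free zeros. Together they are the map \eqref{eq:F} in the coordinates $(V,\xi)$. As approximate solution take $\xi=0$ and
$$V^n=V^\infty+\sum_{j\in\Z}\big(V^0(\cdot+jL)-V^\infty\big)\ .$$

Since $r_0$ is real, \eqref{eq:zeros} gives $\Im x_k=O(e^{-2\gamma|x_k|})$. In the region $|\Re u|\le n+2$, $\frac12\le|\Im u|\le\frac32$, freezing therefore changes the logarithm of the Blaschke products by $O(e^{-\gamma n})$. Altering the zeros beyond $L/2$ changes it by $O(e^{\gamma L/2-\pi(L/2-n)/2})$. Both errors tend to zero. The estimates of Section~\ref{sec:chart} now give the following, uniformly in $n$.
\begin{enumerate}[label=(\alph*)]
\item $\cF_0$ and $\cF_1$ are holomorphic and bounded on a ball of fixed radius about $(V^n,0)$. Their values at the centre tend to zero.
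\item At the centre, $\partial_\xi\cF_1$ is strictly diagonally dominant, by a fixed margin.
\item The bound \eqref{eq:decay} holds for $|\Re u|\le L/2$.
\item If, inside these balls, $V$ converges locally uniformly and $\xi$ termwise as $n\to\infty$, then $Y$, $\cF_0$ and $\cF_1$ converge in the same sense to their non-periodic counterparts.
\end{enumerate}
By (a) and (b) we can eliminate $\xi=\xi_n(V)$ on a ball of fixed radius, and obtain maps $\cF_{(n)}(V)$. Property (d) passes to these maps, because $\xi(V,0)$ is locally unique. By Cauchy's formula it passes to their derivatives.

\medskip\noindent$\bullet$ {\em Convergence of the reduced maps:}
In the definition of $F_\infty$ let $\ell$ consist of point evaluations. The $e_j$ can be taken to decay exponentially, because for every $e\in H_w$ the function $D_{V^0}(V^\infty s*e)-e$ does so, as does $\dot Y$. Border the derivative of $\cF_{(n)}$ at $V^n$ with $\ell$ and with the sums of the $L$-translates of the $e_j$. We claim that these operators of index zero have uniformly bounded inverses.

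First, there is a fixed compact set $X\subset\overline\Sb_{1/2}$ such that
\begin{equation}\label{eq:elliptic}
\|v\|\le C\big(\|D_{V^n}v\|+\sup\nolimits_X|v|\big)\ .
\end{equation}
Indeed, $V^n$ is bounded away from zero near $|\Im u|=1-w$. Solving the definition of $D_{V^n}v$ for $v^\pm$ near the boundary bounds $\|v\|$ by $C(\|D_{V^n}v\|+\sup_{\Sb_{1/2}}|v|)$. At a large distance from $L\Z$ the function $V^n$ is close to $V^\infty$. There, $v=s*(v^++v^-)$ bounds $|v|$ on $\Sb_{1/2}$ by $C\|D_{V^n}v\|$ plus an arbitrarily small multiple of $\|v\|$. This proves \eqref{eq:elliptic}.

Now suppose that the bordered operators send unit vectors $(v_n,\lambda_n)$ to vectors tending to zero. By (d), every local limit of $(v_n,\lambda_n)$ lies in the kernel of the non-periodic bordered operator, and so vanishes. By (c), the variations $\dot Y$ then tend to zero in norm. Hence so does $D_{V^n}v_n$, contradicting \eqref{eq:elliptic}. This proves the claim.

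The inverse function theorem now gives uniformly bounded reduced maps $F_n$ on a fixed ball in $\C^d$. By (d) and local uniqueness, they converge to $F_\infty(\cdot,0)$. Their zeros are periodic solutions.

\medskip\noindent$\bullet$ {\em Conclusion:}
By part i), $F_n$ has zeros tending to $0$. The corresponding periodic solutions are real by Proposition~\ref{prop:per}, and they converge locally uniformly to $T^0$. So $T^0$ is real. Its distant zeros are then real too, and we may repeat the construction with real choices throughout.

By Proposition~\ref{prop:per}, all zeros of $F_n$ are now real and simple. Join two of them by the segment $V_t$, and put $\xi_t=\xi_n(V_t)$. The resulting $T_t$ are real and holomorphic on $\Sb_2$, and $w$ is admissible for all of them. By Lemma~\ref{lem:sign} and Proposition~\ref{prop:per}, the derivatives of $(\cF_0,\cF_1)$ along this path have parity $1$. Both $\partial_\xi\cF_1$ and the bordered derivative of $\cF_{(n)}$ stay invertible along the path. So this parity is also the product of the signs of the two Jacobians of $F_n$. Lemma~\ref{lem:EL} gives $d=0$, and part ii) follows from Lemma~\ref{lem:chart}. \qed

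\begin{proof}[Proof of Theorem~\ref{thm:real}]
We have shown that $T$ is real. On the real axis we then have $|t^+|^2=1+Y$, which tends to $1$ faster than any exponential. Since $e^{\pm\theta}$ is imaginary on $\Im u=1$, the expansion \eqref{eq:E} shows that $E_\pm$ are real. The solutions with $E\le M$ form a compact and discrete set.
\end{proof}

\section{Classification of solutions to the T-system}\label{sec:class}

A \textsl{branch} is an analytic family $T(r)\in\Sol(r)$ defined for all $r>0$. By Proposition~\ref{prop:mass}\,ii), two branches which meet are equal.

\subsection{Continuation to large volume}

\begin{proposition}\label{prop:branch}
Every solution with $r>0$ lies on a branch. Along each branch, $T\to0$ uniformly on $\Sb_{7/8}$ as $r\to\infty$.
\end{proposition}

\begin{proof}
$\bullet$ {\em A differential inequality for the energy:}
Let $0<r_1<r_2$ and $\delta>0$. Take $C$ from Lemma~\ref{lem:apriori}, so large that $\Re E+C\ge1$. Over the region $0\le\arg r\le\gamma\eta$, $r_1\le|r|\le r_2$, consider the following function on $\cS$:
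$$H=\pm\arg(E+C)-\frac{\eta'}\eta\arg r-\arg\Big(1-\frac{r_1}r\Big)+\arg\Big(1-\frac r{r_2}\Big)-\delta\,(\Re E+C)\ .$$
All terms after the first are non-positive; at the two real corners we give the undefined term the value $0$. Over the boundary we have $H\le0$. For real $r$ this is Theorem~\ref{thm:real}, and elsewhere it follows from $|\arg(E+C)|\le\gamma\eta'$.

Suppose $\sup H>0$. The function $H$ is upper semicontinuous, so the supremum is attained, by Corollary~\ref{cor:compact}. The values of $r$ at which it is attained form a compact subset of the interior. This subset is also open, since $H$ is harmonic, and hence constant, on the discs of Proposition~\ref{prop:mass}\,i) through maximum points. This is impossible, so $H\le0$. Let $\delta\to0$ and $r_2\to\infty$. On a local branch as in Proposition~\ref{prop:mass}\,ii), the Cauchy--Riemann equations now give
$$\Big|\frac{d\log(E+C)}{d\log r}\Big|\le\frac{\eta'}\eta+\frac{r_1}{r-r_1}\qquad\text{for } r>r_1\ .$$
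As $r_1$ is arbitrary, $E$ stays bounded over compact subsets of $(0,\infty)$. By Corollary~\ref{cor:compact} and Proposition~\ref{prop:mass}\,ii), the local branch extends to all $r>0$. As $\eta'>\eta$ is arbitrary, $E=O(r^{1+\delta})$ for $r\to\infty$ and every $\delta>0$.

\medskip\noindent$\bullet$ {\em Smallness of $T$:}
By Lemma~\ref{lem:bound}, $|T|\le C_0$ on $\Sb_{15/16}$, with $C_0$ depending only on $G$. Let $r$ be large and $|x|\ge x_r:=\frac{2\delta}\gamma\log r$. By Lemma~\ref{lem:apriori}\,ii), $\log|t_a(v+\frac32i)|\ge-Cr^{1-\delta}$ on a subset of $[x,x+1]$ of measure at least $\frac12$. There $|T_a(v+\frac32i)|\ge e^{\kappa r}$ by \eqref{eq:p}, and so $|T_a(v-\frac i2)|\le Ce^{-\kappa r}$ by \eqref{T}. Every point of $\Sb_{7/8}$ has distance at most $x_r+3$ from such a subset of the line $\Im u=-\frac12$. The two-constants theorem in $\Sb_{15/16}$ gives
$$\log|T_a|\le C-\kappa\,r\,e^{-Kx_r}\qquad\text{on }\Sb_{7/8}\ ,$$
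with an absolute constant $K$. For $\delta<\gamma/(2K)$ this tends to $-\infty$.
\end{proof}

\subsection{Quantum numbers}

Fix a label $(c,\cJ)$ and $r>0$. A \textsl{configuration} is a family of real points $x_{a,J}$, indexed by $J\in\Lb_a\setminus\cJ_a$, with
$$m_ar\sinh\gamma x_{a,J}=2\pi J+m_a\xi_{a,J}\ ,\qquad\xi\in\ell^\infty\ .$$
Thus the particles will appear as gaps in the sequence of real zeros. The counting functions of a configuration are $\nu_a(u)=K-\frac12+\#\{J\ge K\,|\,x_{a,J}<u\}$, for any sufficiently negative $K\in\Lb_a$. They satisfy
\begin{equation}\label{eq:count}
|2\pi\nu_a(u)-m_ar\sinh\gamma u|\le m_a\|\xi\|+2\pi(|\cJ_a|+1)\ .
\end{equation}
A Blaschke product with real zeros and sign $(-1)^{n(u)}$, where $n$ is an integer-valued counting function, has $B^+=\exp(-2\pi i\,s*n)$, as one checks for a single factor. Since $e^{2\pi i\nu_a}=c_a^2$, there is a Blaschke product $B_a$ with zeros $x_{a,J}$ and sign $c_ae^{-\pi i\nu_a}$. It satisfies $B_a^+=c_a\exp(-2\pi i\,s*\nu_a)$.

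We say that $T\in\Sol(r)$ \textsl{has the label} $(c,\cJ)$ if $c_-=c$ and, for some configuration,
\begin{gather}
T=Be^\varphi\ ,\qquad\varphi=s*\log(1+Y)\ ,\label{eq:fact}\\
Z_a(x_{a,J})=2\pi J\ ,\qquad\text{where }\ Z=G\big(2\pi\,s*\nu+\tfrac i2(\varphi^+-\varphi^-)\big)\ .\label{eq:bethe}
\end{gather}
Note that \eqref{eq:fact} implies
\begin{equation}\label{eq:YZ}
Y_a^+=c_a^2\,e^{-iZ_a}\prod_{b\sim a}(1+Y_b)^{1/2}\ .
\end{equation}
Call $T$ \textsl{small} if $\sup_{\Sb_{7/8}}|T|<\delta_1$, where $\delta_1$ is a sufficiently small constant depending only on $G$.

\begin{lemma}\label{lem:label}
Every small $T\in\Sol(r)$, $r>0$, has a unique label. This label is constant along a branch as long as the branch stays small.
\end{lemma}

\begin{proof}
As in the periodic case, the zeros in $\Sb_{15/8}$ lie in $\overline\Sb_{1/8}$, and $T=Be^\varphi$ for some Blaschke products $B_a$. The boundedness needed for this comes from Lemma~\ref{lem:asy}\,iii). Since $|B_b|\le2\delta_1$ on $\Im u=\frac12$, its zeros $x$ satisfy $\sum_xs(v-\Re x)\ge\kappa\log(1/\delta_1)$ for all real $v$. The derivative of the real function $\frac i2\log(Y_a^+/Y_a^-)$ is $2\pi\sum s(u-x)+O(\delta_1)$, summed over the zeros of the $B_b$ with $b\sim a$. It has a large positive real part on $\Sb_{1/4}$, so this function is injective there. At a zero of $T_a$ its value is real, because $Y_a^\pm=-1$. Hence the zero is real. It is simple because $(\log Y_a^+)'\ne0$.

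Put $c=c_-$. Number the zeros far to the left by \eqref{eq:zeros}; this fixes the counting functions $\nu_a$. As $u\to-\infty$, the difference $2\pi\nu_a-m_ar\sinh\gamma u$ approaches a sawtooth function of mean zero whose period shrinks to zero. So $2\pi s*\nu_a-\mu_ar\sinh\gamma u\to0$. Since $t^+\to c$, the product $B_a$ has the required sign, and \eqref{eq:bethe} holds far to the left. By \eqref{eq:YZ}, the increasing function $Z_a/2\pi$ maps the zeros of $T_a$ injectively into $\Lb_a$. By Lemma~\ref{lem:asy} it misses only a finite set $\cJ_a$, and the resulting $\xi$ is bounded. Along a branch, Lemma~\ref{lem:asy} is locally uniform. So each zero, and the value of $Z_a$ at it, varies continuously.
\end{proof}

\begin{lemma}\label{lem:large}
Given a label, for all sufficiently large $r$ there is exactly one small solution with this label. It is $O(e^{-\kappa r})$ on $\Sb_{7/8}$ and has the asymptotics of Theorem~\ref{thm:class}\,ii).
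\end{lemma}

\begin{proof}
Constants may depend on the label.

\medskip\noindent$\bullet$ {\em A contraction:}
Put $y_a=Z_a-m_ar\sinh\gamma u$. Equation \eqref{eq:bethe} says that $\xi$ is a fixed point of $\Gamma(\xi)_{a,J}=-y_a(x_{a,J})/m_a$. Since $s*Gm\sinh\gamma u=m\sinh\gamma u$, the estimate \eqref{eq:count} gives
\begin{equation}\label{eq:ball}
\|\Gamma(\xi)\|\le\cos\gamma\,\|\xi\|+C\ ,
\end{equation}
with $C$ independent of $r$, provided that $|\Im\varphi^+|\le2$ at the points $x_{a,J}$. So all small solutions with this label have $\xi$ in the ball of radius $C/(1-\cos\gamma)$.

For $\xi$ in this ball and large $r$, the unit interval around a real point $u$ contains at least $\kappa r\cosh\gamma u$ zeros of each $B_a$. Thus Lemma~\ref{lem:phi} applies with $\delta=e^{-\kappa r}$, and expresses $\varphi$ in terms of $\xi$. Moreover $\varphi=O(e^{-\kappa r-\pi|u|/2})$ on $\Sb_{9/5}$. This makes $\Gamma$ a map of the ball into itself. A variation $\dot\xi$ moves the points by $O(\|\dot\xi\|/r)$, and $y'$ is bounded. So the motion of the evaluation point and the change of $\varphi$ contribute $O(\|\dot\xi\|/r)$ to the variation of $\Gamma$. The change of $\nu$ contributes at most
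$$\frac{\|\dot\xi\|}{m_a}\sum_{b\sim a}\int\frac{2\pi\,s(x_{a,J}-v)}{\gamma r\cosh\gamma v}\,d\nu_b(v)=\big(\cos\gamma+O(1/r)\big)\|\dot\xi\|\ ,$$
by \eqref{eq:count} and an integration by parts. So $\Gamma$ has a unique fixed point for large $r$. This proves uniqueness.

For this fixed point put $T=Be^\varphi$. Since $Z_a'=m_a\gamma r\cosh\gamma u+O(1)>0$, the points $x_{a,J}$ increase strictly with $J$. By \eqref{eq:YZ}, $Y_a^+=-1$ at these points. Lemma~\ref{lem:ext} shows that $T$ is an entire solution of \eqref{T}.

\medskip\noindent$\bullet$ {\em Asymptotics:}
For $J\in\cJ_a$ define $u_{a,J}$ by $Z_a(u_{a,J})=2\pi J$, and let $M_a(u)$ be the number of these points to the left of $u$. For any $J\in\Lb_a$ we have, away from the jumps,
$$2\pi(\nu_a+M_a)=Z_a+\omega_a\ ,\qquad\omega_a=\sum_{k\ge1}\frac2k\sin k(Z_a-2\pi J)\ .$$
In $s*\omega$ we shift the contour for each exponential $e^{\pm ikZ_a}$ by $\pm\frac i8$. This gives $s*\omega=O(e^{-\kappa r-\pi|u|/2})$ on $\overline\Sb_{3/4}$. So the function $\psi=2\pi s*\nu-\mu r\sinh\gamma u$ satisfies $\psi=s*(G\psi-2\pi M)$ up to an error of that size. By \eqref{eq:inv} and \eqref{eq:Phi},
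\begin{equation}\label{eq:tplus}
t^+=c\,e^{-i\psi+\varphi^+}=c\,\exp\big(2\pi i\,\Phi*M+O(e^{-\kappa r-\gamma|u|})\big)\qquad\text{on }\overline\Sb_{3/4}\ .
\end{equation}
The limit at $-\infty$ is $c$. The limit at $+\infty$ is again a sector, because $\int\Phi=(2-G)^{-1}$. So $T\in\Sol(r)$ by Lemma~\ref{lem:crit}.

We have $y=-2\pi G\Phi*M+O(e^{-\kappa r})$. Hence the numbers $\gamma u_{a,J}$ solve \eqref{BY} up to $O(e^{-\kappa r})$, and they differ from $\theta_{a,J}$ by $O(e^{-\kappa r})$. Thus \eqref{eq:tplus} gives the first formula of Theorem~\ref{thm:class}\,ii). The second follows by inserting \eqref{eq:Phi} into \eqref{eq:tplus} and comparing with \eqref{eq:E}, where $e^{\mp\theta}=\pm ie^{\mp\gamma u}$ at the point $u+i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:class}}

By Proposition~\ref{prop:branch}, evaluation at any $r>0$ is a bijection from the set of branches onto $\Sol(r)$. Each branch is eventually small, so Lemma~\ref{lem:label} assigns a label to it. Two branches with the same label agree for large $r$ by Lemma~\ref{lem:large}, and hence are equal.

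Given a label, take the branch through the solution of Lemma~\ref{lem:large} at some large $r$. Increase $r$. As long as the branch is small, it keeps its label and is therefore $O(e^{-\kappa r})$ on $\Sb_{7/8}$. So it stays small forever. Thus every label occurs, and ii) holds. The sector $c_-$ is constant along a branch, by continuity. The definition of the label is invariant under diagram automorphisms. \qed

\section{The ultraviolet limit of the Yang--Lee model}\label{sec:UV}

We now prove Theorem~\ref{thm:YL}. Here $\gamma=\frac\pi3$, there is a single function $T=Y$, and $G$, $m$, $\mu$ and $c$ are replaced by $1$. The bijection is a case of Theorem~\ref{thm:class}. Iterating \eqref{eq:YL} shows that $Y$ has period $\frac{5\pi i}3$ in $\theta$. It is real on $\Im\theta=-\frac{5\pi}6$, and therefore also for real $\theta$. It remains to compute the limit along a fixed branch with $k$ particles. Put $L=\log(1+T)$.

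\subsection{The zeros stay real}

\begin{lemma}\label{lem:persist}
Equations \eqref{eq:fact} and \eqref{eq:bethe} hold for all $r>0$, with points $x_J$ increasing in $J$. There is an absolute constant $\lambda<1$ with $-\lambda\le T\le2$ on $\R$. Moreover $|\Im\varphi^+(x_J)|\le\frac\pi3$.
\end{lemma}

\begin{proof}
On each horizontal line in $\Sb_{1/2}$, Poisson's inequality gives $\sup|T|^2\le1+\sup|T|$. So $|T|\le2$ there, and $T$ is uniformly Lipschitz on $\R$.

Consider the values of $r$ for which all zeros in $\overline\Sb_1$ are real and simple and \eqref{eq:bethe} holds. For these, $1+T=|T^+|^2>0$ on $\R$, and \eqref{eq:fact} holds as before. They form an open set containing all large $r$. For such $r$, let $T(v)<0$, where $v$ lies in the interval $X$ between two consecutive zeros, at distances $d_1,d_2$ from them. We have $L\le\log3$ and
$$\log3\int_d^\infty s=\frac{\log3}\pi\arctan e^{-\pi d/2}\le\operatorname{artanh}e^{-\pi d/2}=-\tfrac12\log\beta(d)\ .$$
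Using this for $d_1$ and $d_2$ in \eqref{eq:fact} gives
$$|T(v)|\le|B(v)|^{1/2}\exp\int_Xs(v-v')L(v')\,dv'\le|B(v)|^{1/2}\ .$$
If $T(v)\le-\frac12$, the Lipschitz bound makes the integral less than a negative absolute constant. This proves $T\ge-\lambda$. So at a limit point of our set of $r$ there are no zeros on $|\Im u|=1$, and those in $\Sb_1$ are real. They remain distinct, since $Z$ takes distinct values at them. Hence the set is closed, and equals $(0,\infty)$.

Let $x$ be a zero and put $b=|\beta(v-x)|$. Then $-\sqrt b\le T(v)\le2b$. Since $(1+2b)(1-\sqrt b)\le1$, we get $|L(v)|\le-\log(1-\sqrt b)$. As $L(x)=0$,
\begin{equation}\label{eq:Imphi}
\Im\varphi^+(x)=\frac1{2\pi}\int L(v)\,\frac{\beta'}\beta(v-x)\,dv\ .
\end{equation}
Its modulus is at most $-\frac1\pi\int_0^1\log(1-\sqrt b)\,db/b=\frac\pi3$.
\end{proof}

Renumber the zeros by $I=J+\#\{j\,|\,J_j<J\}$. Then $I$ runs over $\Z+\frac12$ with the pairs $n_j\pm\frac12$ removed. Put $g(d)=2\pi\int_d^\infty s$. The mean of the two limits of $\nu$ at the zero is $2J-I$, so \eqref{eq:bethe} becomes
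\begin{equation}\label{eq:force}
\pi I=\sum_{I'>I}g(x_{I'}-x_I)-\sum_{I'<I}g(x_I-x_{I'})-\Im\varphi^+(x_I)\ .
\end{equation}
Let $x_-<x_+$ be the consecutive zeros between which $I$ changes sign, and let $u_0$ be their midpoint.

\begin{lemma}\label{lem:plateau}
As $r\to0$ we have $\sum_Ie^{-\pi|x_I-u_0|/2}\to0$. The functions $T(u_0+\cdot)$ converge locally uniformly on $\R$ to a constant $T_0$. It equals $\frac{1+\sqrt5}2$ if $0\notin\{n_j\}$, and $\frac{1-\sqrt5}2$ otherwise.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:persist}, the estimate \eqref{eq:ball} applies for all $r$, so $\xi$ is bounded uniformly in $r$. Put $l=\frac1\gamma\log\frac1r$. There are thus at most $Ce^{\gamma d}$ zeros with $|x|\le l+d$, for $d\ge0$, and there are zeros within a bounded distance of $\pm l$. So some gap between consecutive zeros has length tending to infinity, and the sum in the lemma, formed with its midpoint, tends to zero. At the right end of this gap, \eqref{eq:force} gives $\pi I\ge-\frac\pi3-o(1)$, and so $I>0$. Likewise $I<0$ at the left end. Hence this gap is $(x_-,x_+)$.

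The sign of $T$ in the gap is $(-1)^\nu=(-1)^{I-1/2}$, where $I$ belongs to $x_+$. It is positive exactly if $0\notin\{n_j\}$. Any local limit of $T(u_0+\cdot)$ has this sign and solves $\log|T|=s*\log(1+T)$. Let $p$ and $q$ be the infimum and the supremum of its modulus. In the positive case $q^2\le1+q$ and $p^2\ge1+p$, so $p=q$. In the negative case $q<1$, $q^2\le1-p$ and $p^2\ge1-q$. These give $q^2-p^2\le q-p$ and $p+q>p^2+q\ge1$, so again $p=q$. The constant solves $T_0^2=1+T_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:YL}}

The function $Z-r\sinh\gamma u$ tends to $-2\pi k$ at $+\infty$. This holds for large $r$ by the proof of Lemma~\ref{lem:large}, and then for all $r$ by continuity. With \eqref{eq:E} and \eqref{eq:YZ}, we obtain for large $I$ that $r\sinh\gamma x_I+2\sqrt3E_+e^{-\gamma x_I}=2\pi I+O(I^{-5/4})$. Equivalently,
\begin{equation}\label{eq:xI}
\gamma x_I=\log\frac{4\pi I}r-\frac A{I^2}+O(I^{-9/4})\ ,\qquad A=\frac{\sqrt3\,rE_+}{4\pi^2}-\frac{r^2}{16\pi^2}\ .
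\end{equation}
Sum \eqref{eq:force} over $0<I<n$. The left side gives $\pi(\frac12n^2-\Sigma)$, where $\Sigma$ is the sum of the positive numbers among the $n_j\pm\frac12$. On the right, the terms with both indices in the range cancel. Letting $n\to\infty$ and using Lemma~\ref{lem:sum}, we obtain
\begin{equation}\label{eq:sumrule}
\frac{rE_+}2-\frac{r^2}{8\sqrt3}=\pi\Sigma-\frac\pi{12}-\sum_{I'<0<I}g(x_I-x_{I'})-\sum_{I>0}\Im\varphi^+(x_I)\ .
\end{equation}
As $r\to0$, the first sum tends to zero by Lemma~\ref{lem:plateau}. The second is evaluated by the usual dilogarithm computation \cite{Za1,KP}. By \eqref{eq:Imphi}, \eqref{eq:fact} and Lemma~\ref{lem:plateau}, it equals
$$\frac1{2\pi}\int_{u_0}^\infty L\,\frac{B'}B+o(1)=\frac1{2\pi}\int_{u_0}^\infty L\,\Big(\frac{T'}T-\varphi'\Big)+o(1)\ .$$
Here $\int_{u_0}^\infty LT'/T=\mathrm{Li}_2(-T(u_0))$. Since $s'$ is odd,
$$\int_{u_0}^\infty L\varphi'=\iint_{v<u_0<u}L(u)\,s'(u-v)\,L(v)\,dv\,du\ \longrightarrow\ -\tfrac14\log^2(1+T_0)\ .$$
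For $\phi=\frac{1+\sqrt5}2$ one has the classical values $\mathrm{Li}_2(-\phi)=-\frac{\pi^2}{10}-\log^2\phi$ and $\mathrm{Li}_2(1/\phi)=\frac{\pi^2}{10}-\log^2\phi$. So the second sum in \eqref{eq:sumrule} tends to $-\frac\pi{20}$ if $0\notin\{n_j\}$, and to $\frac\pi{20}$ otherwise. In the first case $\Sigma=2\sum_{n_j>0}n_j$, and in the second there is an additional $\frac12$. Dividing \eqref{eq:sumrule} by $2\pi$ gives the constants
$$-\tfrac1{24}+\tfrac1{40}=-\tfrac1{60}\qquad\text{and}\qquad\tfrac14-\tfrac1{24}-\tfrac1{40}=\tfrac{11}{60}\ .$$
The same computation with the zeros $I<0$ gives $E_-$. \qed

\section{Discussion and outlook}\label{sec:out}

Our results concern the functional equations. They show that these equations alone produce the expected list of states, with no missing and no spurious solutions. We have not constructed a field theory Hamiltonian with this spectrum. Two further problems seem natural.

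\subsubsection*{a) The ultraviolet limit in higher rank}

Theorem~\ref{thm:class} provides the branches for all $r>0$, and their limits should reproduce the characters of the corresponding coset models. The proof of Lemma~\ref{lem:persist}, however, uses numerical estimates specific to the Yang--Lee model. In general we do not know that the real zeros stay real as $r\to0$.

\subsubsection*{b) Pairs of Dynkin diagrams}

For the T-systems of pairs of Dynkin diagrams, the Y-functions are ratios of T-functions and have poles. The construction of the sign in Section~\ref{sec:sign} depends mainly on the map $T\mapsto T^+T^-$ and may carry over. A substitute for Lemma~\ref{lem:bound} would be needed.

\appendix
\section{Appendix}

\subsection{A double sum}

\begin{lemma}\label{lem:sum}
Let $\gamma=\frac\pi3$. Let the increasing sequence $x_I$ be defined for all but finitely many positive $I\in\Z+\frac12$, and satisfy the expansion in \eqref{eq:xI}. Then for integers $n\to\infty$,
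$$\sum_{0<I<n<I'}g(x_{I'}-x_I)=\frac{\pi n^2}2-\frac\pi{12}-\frac{2\pi^2}{\sqrt3}\,A+o(1)\ .$$
\end{lemma}

\begin{proof}
Put $\rho=I'/I$ and $k(\rho)=g(\gamma^{-1}\log\rho)=2\arctan\rho^{-3/2}$. Each fixed $I$ contributes $O(n^{-1/2})$, so finitely many values do not matter. By Taylor's formula, the sum equals
$$\sum k(\rho)+A\sum\rho\,k'(\rho)\,(I^{-2}-I'^{-2})+O(n^{-1/4})\ ,$$
where now all half-integers $0<I<n<I'$ occur. In the integrals below we substitute $\rho=e^{\gamma v}$, so that $k'(\rho)\,d\rho=-2\pi s(v)\,dv$, and we use $\int_0^\infty s(v)\cosh\gamma v\,dv=1/(4\cos\gamma)$.

The second sum is a Riemann sum with limit
$$\int_1^\infty k'(\rho)\,(\rho-\rho^{-1})\log\rho\;d\rho=-4\pi\gamma\,\frac d{d\gamma}\,\frac1{4\cos\gamma}=-\frac{2\pi^2}{\sqrt3}\ .$$
To the first sum we apply the midpoint rule on unit squares, for the function $F(x,y)=k(y/x)$ on $0<x<n<y$. The squares with $x<1$ and the fourth derivatives contribute $O(n^{-1/2})$. The main term is
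$$\iint F=-n^2\int_1^\infty k'(\rho)\Big(\frac{\rho+\rho^{-1}}2-1\Big)d\rho=\frac{\pi n^2}2\ ,$$
and the correction is
$$-\frac1{24}\iint\Delta F=\frac1{24}\int_1^\infty k'(\rho)\,(\rho+\rho^{-1})\,d\rho=-\frac\pi{12}\ .$$
Adding the three terms proves the lemma.
\end{proof}

\end{document}
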